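\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{thmtools}
\usepackage{cleveref}
\usepackage{microtype}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\st}{\,:\,}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\diag}{diag}

\title{Read-once determinants can be hit with $(\log n)^{1+o(1)}$ random bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M=A_0+x_1A_1+\dots+x_nA_n$ be a matrix over a field of characteristic zero, where $A_1,\dots,A_n$ have rank at most one. We construct an explicit list of
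$$
n^{2^{O(\sqrt{\log\log n})}}
$$
integer points, depending only on $n$, such that every such $M$ attains its generic rank at most of the points. Choosing a point takes $(\log n)^{1+o(1)}$ random bits, and $\log n$ bits are necessary. The previous bound was $O(\log^2 n)$, even for bipartite matching. It was obtained by derandomizing the Isolation Lemma.

As a consequence, linear representations of transversal matroids and gammoids can be computed deterministically in time $n^{(\log n)^{o(1)}}$.
\end{abstract}

\section{Introduction}

Mulmuley, Vazirani, and Vazirani \cite{MVV87} devised the Isolation Lemma to keep a symbolic determinant from vanishing. If weights $w$ single out one perfect matching of a graph, then the determinant survives the substitution $x_e=t^{w(e)}$. Faber \& Harris \cite{FH26} recently found the exact worst-case probability that uniformly random weights are isolating. The main open question about the lemma is how much of this randomness its applications need. For arbitrary hypergraphs on $n$ vertices, $\Omega(n)$ random bits are required \cite{CRS95}, so large savings must come from the structure of the application.

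Fenner, Gurjar, and Thierauf \cite{FGT16} isolated a bipartite perfect matching with $O(\log^2 n)$ random bits. Gurjar \& Thierauf \cite{GT17} extended this to matroid intersection. They obtained a hitting set of size $n^{O(\log n)}$ for \emph{read-once determinants}, that is, determinants of matrices
\begin{equation}\label{eq:M}
M(x)=A_0+\sum_{e=1}^n x_eA_e, \qquad \rk A_e\leq 1 \text{ for } e\in[n].
\end{equation}
(A hitting set is a set of points on which no nonzero polynomial of the class vanishes identically.) A version over smaller finite fields, again of size $n^{O(\log n)}$, appears in \cite{GRSZ26}.

Two neighboring problems were settled in 2026. Hoza derandomized isolation for paths, proving $\mathrm{NL}=\mathrm{UL}$; see \cite{PV26}. Chatterjee, Ghosh, Gurjar, Raj, and Thierauf \cite{CGGRT26} placed bipartite matching in NC; see also \cite{KS26}. Their test replaces the variables by matrices, and it does not supply scalar values for them. To our knowledge, no explicit hitting set of size $n^{o(\log n)}$ was known, even for the determinants of bipartite graphs.

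We bring the number of random bits down from $O(\log^2 n)$ to $(\log n)^{1+o(1)}$. All fields in this paper have characteristic zero, logarithms are in base two, and $n\geq 4$. The rank of a matrix of polynomials is taken over the field of rational functions.

\begin{theorem}\label{thm:main}
There are polynomials $G_1,\dots,G_n\in\Z[t]$ of degree at most
\[
N=n^{2^{O(\sqrt{\log\log n})}},
\]
computable deterministically in time $N^{O(1)}$, such that
\[
\rk M(G_1(t),\dots,G_n(t))=\rk M(x)
\]
for every matrix $M$ of the form \eqref{eq:M}, of any dimensions. In particular, $\rk M(G(j))=\rk M(x)$ for all but at most $nN$ integers $j$.
\end{theorem}

Every affine form is a $1\times 1$ matrix of the form \eqref{eq:M}, so a hitting set needs more than $n$ points. Thus the exponent $1+o(1)$ is best possible. We stress that the $G_e$ are not monomials: the theorem replaces the Isolation Lemma in this application, but it does not produce isolating weights.

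The proof amplifies substitutions that preserve the rank only approximately. We show that when such a substitution loses rank, nearly all of the loss can be repaired by freeing a small, almost pairwise independent sample of the variables. A second substitution on the sample then has a much smaller error. Recursing on a pseudorandom subset of the variables goes back to Ajtai \& Wigderson \cite{AW85}, and truly random sampling in matroids to Karger \cite{Kar98}. We also borrow first-order rank increments from matrix completion \cite{Gee99,BJP18}, and the use of vector scaling \cite{Bar98,For02} to bound ranks, as in \cite{BDWY11}.

\section{Definitions and basic reductions}

A \emph{pencil} over a field $K$ consists of a set $E\subseteq[n]$ and vectors $p_e,q_e$, for $e\in E$, in a finite-dimensional $K$-vector space. Its \emph{rank at $x$} is the rank of the vectors
$$
p_e+x_eq_e \qquad (e\in E),
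$$
where the $x_e$ may lie in an extension of $K$. Its \emph{generic rank} is the rank when the $x_e$ are independent indeterminates. The pencil is \emph{nonsingular} if the generic rank and the dimension of the space both equal $|E|$.

For $J\subseteq E$, the \emph{transversal $J$} is the family consisting of $q_e$ for $e\in J$ and $p_e$ for $e\in E\setminus J$. Suppose that $x_e$ is an indeterminate for $e\in R$ and is zero otherwise. Expanding minors by multilinearity shows that the rank at $x$ is at least the rank of every transversal $J\subseteq R$.

\begin{definition}
A \emph{generator} is a tuple $G=(G_1,\dots,G_n)$ of integer polynomials in finitely many parameters. It has \emph{loss $\beta$} if, for every pencil over every field, the rank at $G$ is at least the generic rank minus $\beta|E|$. Here the parameters are indeterminates over the field of the pencil.
\end{definition}

It is important that the allowed error is proportional to $|E|$, and not to $n$. To prove that a generator has loss $\beta$, it suffices to consider nonsingular pencils, since we can pass to a maximal nonsingular submatrix. The zero generator has loss $1$.

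We need two elementary propositions. Both use the following fact: if a square matrix over a discrete valuation ring has nullity $h$ modulo the uniformizer $\varpi$, then $\varpi^h$ divides its determinant.

\begin{proposition}\label{prop:first}
Let $T,Y,\Lambda,W$ be matrices with $\Lambda T=0$ and $TW=0$, and let $\tau$ be a new indeterminate. Then
$$
\rk(T+\tau Y)\geq \rk T+\rk(\Lambda YW).
$$
Suppose also that $T$ is square of nullity $h$, and that the rows of $\Lambda$ and the columns of $W$ are bases of its two kernels. Then $\tau^{2h-\rk(\Lambda YW)}$ divides $\det(T+\tau Y)$.
\end{proposition}
\begin{proof}
Change bases so that $T=\diag(I,0)$, and let $Y_0$ be the lower right block of $Y$. The upper left block of $T+\tau Y$ is invertible over the power series ring, and its Schur complement is $\tau(Y_0+O(\tau))$. Moreover $\rk Y_0\geq\rk(\Lambda YW)$, with equality under the additional hypothesis. Both claims follow.
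\end{proof}

\begin{proposition}\label{prop:merge}
Let $G$ have loss $\beta$, let $t,v$ be two of its parameters, and suppose that $G$ has degree at most $d$ in $v$. Substituting $t=v^{k}$ gives a generator with loss $\beta+d/k$.
\end{proposition}
\begin{proof}
Fix a pencil, and take a largest nonzero minor at $G$. Its degree in $v$ is at most $d|E|$. If the substitution lowers the rank by $h$, then $(t-v^k)^h$ divides this minor. Hence $hk\leq d|E|$.
\end{proof}

Most of the paper is devoted to the following trade-off between loss and degree.

\begin{theorem}\label{thm:loss}
For every integer $a\geq 2$ there is a one-parameter generator with loss $2^{-a}$ and degree at most
\[
(\log n)^{a\cdot 2^{O(\sqrt{\log a})}}.
\]
It can be computed in time polynomial in $n$ and this bound.
\end{theorem}

\begin{proof}[Proof of \Cref{thm:main}, given \Cref{thm:loss}]
Take $a=\lfloor\log n\rfloor+1$. The degree is then as claimed. Since $2^{-a}n<1$, the generator $G$ attains the generic rank of every pencil.

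Write $M(x)=A_0+BXC$ with $X=\diag(x_1,\dots,x_n)$. For every value of $x$, we have
$$
n+\rk M(x)=\rk\begin{pmatrix}A_0&BX\\ C&-I\end{pmatrix}.
$$
The columns in the left block are constant. Modulo their span, the $n$ columns in the right block form a pencil. So $G$ attains the generic rank of $M$. Finally, every minor of $M$ is multilinear in $x$, and hence has degree at most $nN$ after the substitution.
\end{proof}

\section{A sampling lemma}

A \emph{system} on $E\subseteq[n]$ consists of two families of vectors $(\ell_e)_{e\in E}$ and $(r_e)_{e\in E}$. Write $\rk_\ell$ and $\rk_r$ for their rank functions. For $F\subseteq E$, let $\nu(F)$ be the largest size of a subset of $F$ that is independent in both families. The Cauchy--Binet formula gives
\begin{equation}\label{eq:cb}
\nu(E)=\rk\sum_{e\in E}x_e\ell_er_e^{\mathsf T}.
\end{equation}
By intersecting an $\ell$-basis of $F$ with an $r$-basis of $F$, we also have
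\begin{equation}\label{eq:triv}
\nu(F)\geq \rk_\ell(F)+\rk_r(F)-|F|.
\end{equation}

Call a vector $y\geq 0$ \emph{feasible} if $y(F):=\sum_{e\in F}y_e$ is at most both $\rk_\ell(F)$ and $\rk_r(F)$, for all $F\subseteq E$. Edmonds' intersection theorems for matroids and polymatroids \cite{Edm70} give
\begin{align}
\nu(F)&=\min_{F=F_1\sqcup F_2}\bigl(\rk_\ell(F_1)+\rk_r(F_2)\bigr),\label{eq:edm1}\\
\max_{\substack{y\text{ feasible}\\ y_e\leq\beta\text{ for all }e}} y(E)&=\min_{E=F_0\sqcup F_1\sqcup F_2}\bigl(\beta|F_0|+\rk_\ell(F_1)+\rk_r(F_2)\bigr).\label{eq:edm2}
\end{align}

\begin{definition}
A system is \emph{$\beta$-spread} if there is a feasible $y$ with $y(E)=\nu(E)$ and $y_e\leq\beta$ for all $e$. In that case $\nu(E)\leq\beta|E|$.
\end{definition}

We will show that a sparse sample of a spread system retains most of $\nu(E)$. The samples come from a standard hash family.

\begin{lemma}\label{lem:family}
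Let $0<\kappa\leq\rho\leq1$, with $1/\rho$ a power of two. There is an explicit list $\mathcal R(\rho,\kappa)$ of at most $(2\lceil\log n\rceil/\kappa)^3$ subsets of $[n]$ whose uniformly random member $R$ satisfies
$$
\Pr[e\in R]=\rho,\qquad \rho^2\leq\Pr[e,f\in R]\leq\rho^2+\kappa\rho(1-\rho)\qquad (e\neq f).
$$
\end{lemma}
\begin{proof}
Take the smallest finite field $\mathbb F_{2^w}$ with $2^w\geq\lceil\log n\rceil/\kappa$, and a subset $H$ of density $\rho$. Let $P_e$ be the polynomial whose coefficients are the binary digits of $e-1$. For uniformly random $z,\alpha,\alpha'\in\mathbb F_{2^w}$, set
$$
R=\{e\st \alpha P_e(z)+\alpha'\in H\}.
$$
Given $z$, the events $e\in R$ and $f\in R$ each have probability $\rho$. They are equal if $P_e(z)=P_f(z)$, which has probability at most $\kappa$. Otherwise they are independent.
\end{proof}

The coordinates of a system lie in a finitely generated field, which embeds in $\CC$. So for the rest of this section we work over $\CC$. We write $\|\cdot\|$ for the Euclidean norm of a vector and the Frobenius norm of a matrix. We will use twice that a smooth function on $\mathbb R^E$ which is bounded below has points of arbitrarily small gradient. The next lemma is a form of Barthe's scaling theorem \cite{Bar98}.

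\begin{lemma}\label{lem:scale}
If $y$ is feasible, then there are vectors $u_e$ with
$$
\|u_e\|^2=y_e,\qquad \sum_{e\in E}u_eu_e^*\preceq I,\qquad \dim\spn\{u_e\st e\in F\}\leq\rk_\ell(F)\quad\text{for all }F\subseteq E.
$$
\end{lemma}
\begin{proof}
Assume that the $\ell_e$ span the space. The vector $y$ is dominated by a convex combination of indicator vectors of $\ell$-bases \cite{Edm70}. Since we can shrink the $u_e$ at the end, we may assume that it equals such a combination.

For $z\in\mathbb R^E$, put $Z=\sum_e\exp(z_e)\ell_e\ell_e^*$. By Cauchy--Binet,
$$
\ln\det Z\geq\max_{B\text{ a basis}}z(B)-C\geq\langle y,z\rangle-C
$$
for a constant $C$. The vectors $u_e(z)=\exp(z_e/2)Z^{-1/2}\ell_e$ have rank function $\rk_\ell$ and satisfy $\sum_eu_e(z)u_e(z)^*=I$. The gradient of $\ln\det Z-\langle y,z\rangle$ has coordinates $\|u_e(z)\|^2-y_e$. Take a sequence along which the gradient tends to zero and the vectors converge. Ranks cannot increase in the limit.
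\end{proof}

\begin{lemma}\label{lem:sample}
Consider a $\beta$-spread system, and let $R$ be a random member of $\mathcal R(\rho,\beta)$. Then
$$
\Ex\bigl[\nu(E)-\nu(E\cap R)\bigr]\leq 3\sqrt{\beta/\rho}\;\nu(E).
$$
\end{lemma}
\begin{proof}
Write $\nu=\nu(E)$. Take $y$ from the definition of a spread system, and $u_e$ from \Cref{lem:scale}. Set
$$
\xi_e=\frac{\mathbf 1[e\in R]}{\rho}-1,\qquad \Delta_\ell=\sum_{e\in E}\xi_eu_eu_e^*.
$$
We have $\Ex[\xi_e^2]\leq1/\rho$, and $\Ex[\xi_e\xi_f]\leq\beta/\rho$ for $e\neq f$. Also $\sum_f|\langle u_e,u_f\rangle|^2\leq y_e$. Hence
\begin{equation}\label{eq:var}
\Ex\|\Delta_\ell\|^2=\sum_{e,f}\Ex[\xi_e\xi_f]\,|\langle u_e,u_f\rangle|^2\leq\frac1\rho\sum_ey_e^2+\frac\beta\rho\sum_ey_e\leq\frac{2\beta\nu}{\rho}.
\end{equation}
Define $\Delta_r$ in the same way from the other family.

By \eqref{eq:edm1}, we can write $E\cap R=F_1\sqcup F_2$ with $\rk_\ell(F_1)+\rk_r(F_2)=\nu(E\cap R)$. Let $\Pi$ be the orthogonal projection onto $\spn\{u_e\st e\in F_1\}$. Its rank is at most $\rk_\ell(F_1)\leq\nu$, so
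$$
\frac{y(F_1)}\rho\leq\tr\Bigl(\Pi\Bigl(\sum_{e\in E}u_eu_e^*+\Delta_\ell\Bigr)\Bigr)\leq\rk_\ell(F_1)+\sqrt\nu\,\|\Delta_\ell\|.
$$
Adding the corresponding inequality for $F_2$ gives
$$
\frac{y(E\cap R)}{\rho}\leq\nu(E\cap R)+\sqrt\nu\,\bigl(\|\Delta_\ell\|+\|\Delta_r\|\bigr).
$$
The left side has expectation $\nu$. The lemma follows from \eqref{eq:var}, since $2\sqrt2<3$.
\end{proof}

To start the recursion, we will also need a bound for pseudorandom signs.

\begin{lemma}\label{lem:signs}
Consider a system with $|E|=m\geq1$ and $\nu(E)=\nu$. Let $R$ be a random member of $\mathcal R(1/2,\kappa)$, and let $Y_e=1$ for $e\in R$ and $Y_e=-1$ otherwise. Then
$$
\Ex\Bigl[\rk\sum_{e\in E}Y_e\ell_er_e^{\mathsf T}\Bigr]\geq\frac{\nu^2}{m}-\kappa\nu.
$$
\end{lemma}
\begin{proof}
After applying linear maps, we may assume that both families lie in $\CC^\nu$ and have a common basis. Let $L$ have columns $\ell_e$, let $W$ have rows $r_e^{\mathsf T}$, and let $Y=\diag(Y_e)$. For $D=\diag(\exp(z_e/2))$, consider
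$$
\psi(z)=\ln\det(LD^2L^*)+\ln\det(W^*D^{-2}W).
$$
The common basis contributes to both Cauchy--Binet expansions, so $\psi$ is bounded below. Let $\Pi,\Pi'$ be the orthogonal projections onto the column spaces of $DL^*$ and $D^{-1}W$. Both have trace $\nu$, and $\partial\psi/\partial z_e=\Pi_{ee}-\Pi'_{ee}$.

The matrix $\Pi Y\Pi'$ factors through $LDYD^{-1}W=LYW$ and has operator norm at most one. Thus $\rk(LYW)\geq\|\Pi Y\Pi'\|^2$. Since $|\Ex[Y_eY_f]|\leq\kappa$ for $e\neq f$, Cauchy--Schwarz gives
$$
\Ex[\rk(LYW)]\geq\sum_{e,f}\Ex[Y_eY_f]\,\Pi_{ef}\Pi'_{fe}\geq\sum_e\Pi_{ee}\Pi'_{ee}-\kappa\nu.
$$
Now let the gradient of $\psi$ tend to zero, and use $\sum_e\Pi_{ee}^2\geq\nu^2/m$.
\end{proof}

\section{Proof of \Cref{thm:loss}}

Until the last subsection, we fix a generator $G$ with parameters $t$ and loss $\beta\in(0,1]$. Given a pencil over $K$, we write
$$
c_e=p_e+G_e(t)q_e.
$$
Then $(c_e,q_e)_{e\in E}$ is a pencil over $K(t)$ with the same generic rank. From now on, transversals refer to this shifted pencil.

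We look for a transversal of almost full rank inside a sparse sample. To find it, we divide $E$ into layers so that only consecutive layers interact. With its neighbors fixed, each layer is a spread system. We then apply \Cref{lem:sample}, first to the odd layers and then to the even ones.

\subsection{Kernels are spread}

\begin{lemma}\label{lem:spread}
Consider any pencil over $K$. Let $\Lambda$ be a $K(t)$-linear map, and let $r_e$ be vectors over $K(t)$, such that
$$
\Lambda c_e=0\quad\text{for all }e\in E,\qquad \sum_{e\in E}c_er_e^{\mathsf T}=0.
$$
Then the system formed by the vectors $\ell_e=\Lambda q_e$ and $r_e$ is $\beta$-spread.
\end{lemma}
\begin{proof}
By \eqref{eq:edm1} and \eqref{eq:edm2}, it suffices to show that every partition $E=F_0\sqcup F_1\sqcup F_2$ satisfies
$$
\nu(E)-\rk_\ell(F_1)-\rk_r(F_2)\leq\beta|F_0|.
$$
Let $\Lambda'$ be $\Lambda$ followed by the quotient by $\spn\{\ell_e\st e\in F_1\}$. Let $r'_e$ be the image of $r_e$ modulo $\spn\{r_f\st f\in F_2\}$. By \eqref{eq:cb}, the left side is at most
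$$
\nu':=\rk\sum_{e\in F_0}x_e(\Lambda'q_e)(r'_e)^{\mathsf T}.
$$

For $e\in F_1$, the map $\Lambda'$ kills both $q_e$ and $c_e$, so it also kills $p_e$. Therefore it vanishes on
$$
U=\spn\{p_e,q_e\st e\in F_1\}.
$$
This subspace is defined over $K$. So the vectors $p_e,q_e$ with $e\in F_0$, taken modulo $U$, form a pencil over $K$. Let $T$ and $Q$ be the matrices whose columns are the $c_e$ and the $q_e$ of this smaller pencil, and let $W$ have rows $(r'_e)^{\mathsf T}$ for $e\in F_0$.

We have $\Lambda'T=0$. We also have $TW=0$, because $c_e\in U$ for $e\in F_1$ and $r'_e=0$ for $e\in F_2$. Apply \Cref{prop:first} with $Y=Q\diag(x_e)$. It shows that the generic rank of the smaller pencil exceeds its rank at $G$ by at least $\nu'$. Since $G$ has loss $\beta$, we get $\nu'\leq\beta|F_0|$.
\end{proof}

\subsection{Constructing the layers}

Fix a nonsingular pencil with $|E|=m\geq 1$. Let $S\subseteq E$ be a smallest set whose transversal is a basis, and call this basis $B$.

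We use Frank's weight-splitting theorem \cite{Fra81}. It states that if $B$ is a minimum-cost common basis of two matroids under integer costs, then the cost function is a sum $w_1+w_2$ of integer functions such that $B$ is a $w_i$-minimum basis of the $i$th matroid. Here the ground set consists of the $2m$ indexed vectors $c_e,q_e$, with costs $0$ and $1$ respectively. The first matroid is the linear one, and the bases of the second are the transversals.

Let $-\pi(e)$ be the $w_2$-weight of the member of $\{c_e,q_e\}$ that lies in $B$. The other member has $w_2$-weight at least $-\pi(e)$. Hence $w_1(c_e)\leq\pi(e)$ and $w_1(q_e)\leq\pi(e)+1$, with equality for the members of $B$. So $B$ is a minimum-weight basis among all $2m$ vectors when
$$
c_e\text{ has weight }\pi(e),\qquad q_e\text{ has weight }\pi(e)+1.
$$

Let $V_i$ be the span of the vectors of weight at most $i$. By minimality, the members of $B$ of weight $i$ form a basis of $V_i/V_{i-1}$. The \emph{layers} are the sets $E_i=\{e\st\pi(e)=i\}$. For $J\subseteq E$, write $J_i=J\cap E_i$ and define
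$$
\Phi_i(J)=\text{the rank in $V_i/V_{i-1}$ of }\{c_e\st e\in E_i\setminus J_i\}\cup\{q_e\st e\in J_{i-1}\},\qquad \Phi(J)=\sum_i\Phi_i(J).
$$
Then $\Phi(S)=m$, and every transversal $J$ has rank at least $\Phi(J)$.

Only $\Phi_i$ and $\Phi_{i+1}$ depend on $J_i$. To describe this dependence, fix $J_{i-1}$ and $J_{i+1}$, and set
$$
Z^-=V_{i-1}+\spn\{q_f\st f\in J_{i-1}\},\qquad Z^+=V_i+\spn\{c_f\st f\in E_{i+1}\setminus J_{i+1}\}.
$$
For $e\in E_i$, let $\ell_e$ be the image of $q_e$ modulo $Z^+$. Choose a basis for the space of linear dependencies among $(c_e)_{e\in E_i}$ modulo $Z^-$, and let $r_e$ list the coefficients of $c_e$ in these basic dependencies. We call this the \emph{system of layer $i$}.

\begin{lemma}\label{lem:layer}
For every choice of $J_{i-1}$ and $J_{i+1}$, the system of layer $i$ is $\beta$-spread, and
\begin{equation}\label{eq:layer}
\Phi_i(J)+\Phi_{i+1}(J)=C+\rk_\ell(J_i)+\rk_r(J_i)-|J_i|
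\end{equation}
for a number $C$ that does not depend on $J_i$. Furthermore, $|S|\leq\beta m$.
\end{lemma}
\begin{proof}
The subspace $U=\spn\{p_f,q_f\st\pi(f)<i\}$ is defined over $K$. Over $K(t)$ it satisfies
$$
Z^-\subseteq U\subseteq V_i\subseteq Z^+.
$$
Also $c_e\in Z^+$ for $e\in E_i$. So \Cref{lem:spread} applies to the pencil on $E_i$ modulo $U$, with $\Lambda$ the quotient by $Z^+$. This proves the first claim.

Let $k$ be the dimension of the space of dependencies. Those supported on $E_i\setminus J_i$ form a subspace of dimension $k-\rk_r(J_i)$. Hence
\begin{align*}
\Phi_i(J)&=\dim(Z^-/V_{i-1})+|E_i|-|J_i|-k+\rk_r(J_i),\\
\Phi_{i+1}(J)&=\dim(Z^+/V_i)+\rk_\ell(J_i),
\end{align*}
which gives \eqref{eq:layer}.

Finally take $J=S$. The vectors $q_e$ with $e\in S_i$ are independent modulo $Z^+$, so $\rk_\ell(S_i)=|S_i|$. The vectors $c_e$ with $e\in E_i\setminus S_i$ form a basis of $V_i/Z^-$, so $\rk_r(S_i)=k=|S_i|$. Therefore $|S_i|\leq\nu(E_i)\leq\beta|E_i|$. Summing over $i$ gives $|S|\leq\beta m$.
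\end{proof}

\begin{lemma}\label{lem:move}
Let $R_1,R_2$ be independent random members of $\mathcal R(\rho,\beta)$. One can choose a set $J\subseteq E\cap(R_1\cup R_2)$, depending on $R_1$ and $R_2$, so that
$$
\Ex[\Phi(J)]\geq m-3\sqrt{\beta/\rho}\;\beta m.
$$
\end{lemma}
\begin{proof}
Start with $J=S$. For each odd $i$, replace $J_i$ by a largest subset of $E_i\cap R_1$ that is independent in both families of the system of layer $i$. These systems depend only on the even layers of $J$. So they do not depend on $R_1$, and the replacements do not affect one another.

By \eqref{eq:triv} and \eqref{eq:layer}, the sum $\Phi_i+\Phi_{i+1}$ was at most $C+\nu(E_i)$ before the replacement. Afterwards it equals $C+\nu(E_i\cap R_1)$. By \Cref{lem:sample}, its expected decrease is at most
$$
3\sqrt{\beta/\rho}\;\nu(E_i)\leq3\sqrt{\beta/\rho}\;\beta|E_i|.
$$

Now condition on $R_1$, and treat the even layers in the same way using $R_2$. Their systems have changed, but they are still $\beta$-spread by \Cref{lem:layer}. Summing the decreases over all layers proves the lemma.
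\end{proof}

\subsection{Combining generators}

Different pencils need different samples, so we put all the samples on one curve. Given a list $Y^{(1)},\dots,Y^{(s)}\in\{0,\pm1\}^n$, Lagrange interpolation gives polynomials $D_e\in\Z[v]$ of degree less than $s$ with
$$
D_e(j)=s!\,Y^{(j)}_e\qquad (j\in[s]).
$$
We say that $D$ \emph{interpolates} the list. Specializing $v$ cannot increase a rank. So, to bound the loss of a generator involving $D$, it suffices to find one good value $v=j$ for each nonsingular pencil.

\begin{proposition}\label{prop:compose}
Let $G'$ be a generator with loss $\beta'$, in parameters disjoint from those of $G$. Let $\beta\leq\rho\leq1$, with $1/\rho$ a power of two. Let $D$ interpolate the indicator vectors of the sets $R_1\cup R_2$, for $R_1,R_2\in\mathcal R(\rho,\beta)$. Then the generator with coordinates $G_e+D_e(v)G'_e$ has loss
$$
3\beta\sqrt{\beta/\rho}+2\rho\beta'.
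$$
\end{proposition}
\begin{proof}
At the value of $v$ corresponding to $R=R_1\cup R_2$, the vectors are $c_e+s!\,G'_eq_e$ for $e\in E\cap R$, and $c_e$ for $e\in E\setminus R$. If the $G'_e$ were independent indeterminates, their rank would be at least $\Phi(J)$, with $J$ as in \Cref{lem:move}.

Modulo $\spn\{c_e\st e\in E\setminus R\}$, the vectors $(c_e,s!\,q_e)_{e\in E\cap R}$ form a pencil over the field $K(t)$. So the actual rank is at least $\Phi(J)-\beta'|E\cap R|$. Take expectations, using \Cref{lem:move} and $\Ex|E\cap R|\leq2\rho m$.
\end{proof}

This is useful only when $\beta'$ is already small. The next proposition lets us reach any constant loss.

\begin{proposition}\label{prop:base}
Let $D$ interpolate the sign vectors of the members of $\mathcal R(1/2,\beta/4)$, and let $\tau$ be a new parameter. Then the generator with coordinates $G_e+\tau D_e(v)$ has loss $\beta-\beta^2/8$.
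\end{proposition}
\begin{proof}
Let $T$ and $Q$ be the $m\times m$ matrices with columns $c_e$ and $q_e$, and let $h\leq\beta m$ be the nullity of $T$. Let $\Lambda,W$ be bases of its left and right kernels. Consider the system formed by the vectors $\Lambda q_e$ and the rows of $W$, and write $\nu=\nu(E)$.

The lowest power of $\tau$ in $\det(T+\tau Q\diag(x_e))$ is $\tau^{|S|}$. By \Cref{prop:first}, \eqref{eq:cb} and \Cref{lem:layer},
$$
2h-\nu\leq|S|\leq\beta m.
$$
If $\nu\leq\beta m/2$, then $h\leq3\beta m/4$, and setting $\tau=0$ already gives the required rank. Otherwise, \Cref{lem:signs} gives a sign vector $Y$ in the list with
$$
\rk(\Lambda Q\diag(Y_e)W)\geq\nu\Bigl(\frac\nu m-\frac\beta4\Bigr)\geq\frac{\beta^2m}8.
$$
By \Cref{prop:first}, the nullity at the corresponding value of $v$ is at most $h-\beta^2m/8$.
\end{proof}

\subsection{Putting it together}

Write $\lambda=\log\log n\geq1$. Starting from the zero generator, a constant number of applications of \Cref{prop:base} gives loss $2^{-65}$. The result has $O(1)$ parameters and degree $2^{O(\lambda)}$. Merging its parameters by \Cref{prop:merge}, we obtain a one-parameter generator $G^{(0)}$ with loss $2^{-64}$ and degree $2^{O(\lambda)}$.

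\paragraph{One step.} Let $c\geq16$ and $a\geq4c$ be integers. Suppose that $G(t)$ and $G'(t')$ are one-parameter generators with losses $2^{-a}$ and $2^{-4c}$, and with degrees at most $d\geq1$ and $d'\geq 1$. Apply \Cref{prop:compose} with $\rho=2^{-a+2c+8}$. The new loss is
$$
2^{-a}\bigl(3\cdot2^{-c-4}+2^{9-2c}\bigr)\leq\tfrac12\cdot2^{-a-c},
$$
and $D$ has degree less than $s\leq(2^{a+1}\lceil\log n\rceil)^6$.

Put $b=2^{a+c+2}$. First substitute $t'=v^{sb}$, after which the degree in $v$ is at most $2d'sb$. Then substitute $t=v^{2d'sb^2}$. By \Cref{prop:merge}, each substitution adds at most $1/b$ to the loss. We obtain a one-parameter generator with loss $2^{-a-c}$ and degree at most
\begin{equation}\label{eq:step}
2sb^2dd'\leq 2^{Ca\lambda}dd',
\end{equation}
where $C$ is an absolute constant.

\paragraph{The recursion.} Fix an integer $g\geq2$, and put $a_j=64g^j$. Suppose that $G^{(j)}$ has loss $2^{-a_j}$ and degree at most $2^{L_j}$. Starting from $G=G^{(j)}$, perform $4(g-1)$ steps, each with $c=a_j/4$ and with $G'$ a copy of $G^{(j)}$ in a new parameter. The result $G^{(j+1)}$ has loss $2^{-a_{j+1}}$. By \eqref{eq:step}, we may take
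$$
L_{j+1}=4g\,(L_j+Ca_{j+1}\lambda),\qquad\text{that is,}\qquad \frac{L_{j+1}}{a_{j+1}\lambda}=4\,\frac{L_j}{a_j\lambda}+4Cg.
$$
Since $L_0=O(\lambda)$, this gives $L_j=O(4^jg\,a_j\lambda)$.

For a target loss $2^{-a}$, choose $g=2^{\lceil\sqrt{\log a}\rceil}$, and let $j$ be least with $a_j\geq a$. Then $j\leq\lceil\sqrt{\log a}\rceil$ and $a_j\leq64ga$. So
$$
L_j\leq a\lambda\cdot2^{O(\sqrt{\log a})},
$$
which is the required degree bound.

The construction consists of $O(1+gj)$ rounds of interpolation, arithmetic and substitution. To bound the coefficients, consider the logarithm of the $\ell_1$-norm of a coordinate polynomial. It is $O(s\log s)$ for an interpolant, it is subadditive under products, and substituting powers of a parameter does not increase it. So the coefficients have at most $(4g)^j2^{O(a_j\lambda)}=2^{O(L_j)}$ bits, and the running time is polynomial in $n$ and $2^{L_j}$.

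\Cref{thm:loss} is proved, and \Cref{thm:main} follows.

\section{Extensions}

The same curve $G$ works for every matrix. So for matrices with bounded integer entries, one sufficiently large value of $t$ works for all of them at once. For bipartite graphs this gives the following.

\begin{corollary}\label{cor:rep}
Given $k\geq 4$, one can compute deterministically, in time $k^{2^{O(\sqrt{\log\log k})}}$, a $k\times k$ integer matrix $Z$ with the following property. For every bipartite graph $H\subseteq[k]\times[k]$, setting the entries outside $H$ to zero leaves a matrix whose rank is the matching number of $H$.

Within the same time bound, one can compute a rational representation of any transversal matroid or gammoid given by a graph with $k$ vertices.
\end{corollary}
\begin{proof}
Apply \Cref{thm:main} with $n=k^2$, and let $b\geq1$ bound the $\ell_1$-norms of the $G_e$. The matrix with entries $G_e(t)$ on $H$ and zero elsewhere has rank equal to the matching number of $H$. Its minors are integer polynomials of $\ell_1$-norm at most $k!\,b^k$. So no nonzero minor vanishes at $t_0=k!\,b^k+2$, and we take $Z_e=G_e(t_0)$.

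Applying this property to the subgraphs of $H$ shows that the columns of the resulting matrix represent the transversal matroid of $H$. Every gammoid is a restriction of the dual of an explicit transversal matroid \cite{IP73}, and a representation of the dual is found by Gaussian elimination.
\end{proof}

Finding a representation of a gammoid is the randomized step in the kernelization method of Kratsch \& Wahlstr\"om \cite{KW20}. Earlier deterministic constructions take quasi-polynomial time; see \cite{LMPSZ18}.

\medskip

If we insist on polynomial size, \Cref{thm:loss} still gives a good approximation. Take $a=\log n/2^{C\sqrt{\log\log n}}$ for a sufficiently large constant $C$, rounded to an integer. We obtain $n^{O(1)}$ explicit points such that every matrix of the form \eqref{eq:M} comes within
$$
n\cdot 2^{-(\log n)^{1-o(1)}}
$$
of its generic rank at one of them.

\medskip

We have not obtained an exact hitting set of polynomial size. We also do not treat positive characteristic, since \Cref{lem:sample,lem:signs} use a Hermitian inner product. Nor do we treat the Tutte matrices of non-bipartite graphs, whose coefficient matrices have rank two; for these, quasi-polynomial isolation is due to Svensson \& Tarnawski \cite{ST17}.

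\end{document}
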